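# The Ricci curvature of the Kähler–Ricci flow is Type I in every $L^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** At every finite-time singularity of the Kähler–Ricci flow on a compact Kähler manifold, we prove that the Ricci curvature satisfies a Type I bound in $L^p$ for all $p<\infty$. On Fano manifolds this establishes the $L^p$ hypothesis of Tian and Zhang in all dimensions. We also prove $|\nabla R|\le C(T-t)^{-3/2}$ and $|\mathrm{Ric}|\le (T-t)^{-1-o(1)}$.

## 1. Introduction

Let $X$ be a compact Kähler manifold of complex dimension $n\ge2$. Let
$$\partial_t\omega=-\mathrm{Ric}(\omega),\qquad \omega(0)=\omega_0,\qquad 0\le t<T<\infty,$$
be a maximal solution, with metrics $g(t)$. For $t\ge T/2$, let $r(x,t)$ be the largest $r\le\sqrt{T-t}$ such that $|\mathrm{Rm}|\le r^{-2}$ on $B_t(x,r)\times[t-r^2,t]$.

### Previous results

The scalar curvature is Type I, that is, $|R|\le C/(T-t)$. This is due to Perelman in the Fano case [ST] and to Jian–Song in general [JS1]. The full curvature tensor is Type I on surfaces, by work of Conlon–Hallgren–Ma, Cifarelli–Conlon–Hallgren–Zhang and Xu–Zhang (see the account in [JS1]). In higher dimensions it need not be Type I, even on Fano manifolds [LTZ].

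For the Ricci tensor, the best general results I know are the following.

* Tian and Zhang [TZ] built a regularity theory for the normalized Fano flow under the hypothesis
$$\sup_{s\ge 0}\int_X|\mathrm{Ric}|^p\,dV_s<\infty\quad\text{for some }p>n.\tag{TZ}$$
They proved this bound for $p=4$, which gives (TZ) for $n\le3$. The case $n\geq4$ was left open. The later proofs of the Hamilton–Tian conjecture [B1, CW] bypass (TZ).
* The estimates of Wang [W] and Bamler–Zhang [BZ], together with the scalar bound, give
$$(T-t)|\mathrm{Ric}|\le C\big((T-t)/r^2\big)^{1/2}.\tag{1}$$
With [B1], this yields a Type I bound in $L^p$ for $p<4$.

### New results

**Theorem 1.** *There are constants $c,C,C_k>0$, depending only on $(X,\omega_0)$ and, for $C_k$, on $k$, with the following properties. Let $x\in X$, $t\in[0,T)$ and $\sigma=T-t$.*

**(a)** *We have*
$$\sigma^{-n}\int_{B_t(x,\sqrt\sigma)}\exp\!\big(c\log^2(2+\sigma|\mathrm{Ric}|)\big)\,dV_t\le C,$$
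*and for every $1\le p<\infty$,*
$$\Big(\frac1{\mathrm{Vol}(X,g(t))}\int_X|\mathrm{Ric}|^p\,dV_t\Big)^{1/p}\le\frac{Ce^{Cp}}{T-t}.$$

**(b)** $|\nabla R|(x,t)\le C\sigma^{-3/2}$.

**(c)** *If $t\ge T/2$, then* $\ \sigma|\mathrm{Ric}|(x,t)\le C\exp\big(C\sqrt{\log(\sigma/r(x,t)^2)}\big)$.

**(d)** *For every $k\ge1$,*
$$|\partial_t^kg|_{g(t)}\le C_k\,\sigma^{-k}\exp\big(C_k\sqrt{\log(T/\sigma)}\big).$$
*In particular, $\sup_X|\mathrm{Ric}|=O\big((T-t)^{-1-\eta}\big)$ for every $\eta>0$.*

Suppose $[\omega_0]=2\pi c_1(X)$. Then $T=1$, and $(1-t)^{-1}\omega(t)$ with $s=-\log(1-t)$ is the normalized flow, which has constant volume. Theorem 1 therefore gives:

**Corollary 2.** *Along the normalized Kähler–Ricci flow on any Fano manifold,*
$$\|\mathrm{Ric}\|_{L^p}\le Ce^{Cp}\quad(1\le p<\infty),\qquad|\nabla R|\le C,\qquad|\mathrm{Ric}|\le Ce^{C\sqrt s}.$$
*In particular, (TZ) holds in every dimension.*

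I do not prove the endpoint bound $|\mathrm{Ric}|\le C/(T-t)$. Part (d) misses it by a subpolynomial factor.

### Method

The starting point is an idea of Bamler–Chow–Deng–Ma–Zhang [BCDMZ, Proposition 3.1]. They rescale the potential of a steady soliton and compare its equation with the shrinker equation that entropy monotonicity supplies in the limit. The limiting potential is then forced to be linear or to exhibit a cone structure.

We make this comparison for the Ricci potential $U$ of a Kähler–Ricci flow, at every scale below $T-t$. The linear alternative is removed by taking $d^cU$ modulo exact forms. This device is due to Jian–Song [JS1], who work modulo closed forms and combine it with hypercontractivity and a compactness argument.

The main new step is Proposition 3. It shows that what remains of the potential decays at the sharp quadratic rate, with an error linear in the defect of the shrinker equation. The proof uses the adjoint heat flow on one-forms, which preserves the weighted Coulomb gauge exactly. An elliptic antecedent is the fact that subquadratic harmonic functions are pluriharmonic on Calabi–Yau manifolds of maximal volume growth, due to Conlon–Hein in the asymptotically conical case and to Chiu [C] in general.

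## 2. Notation and quoted results

Rescale so that $T=1$. As in [JS1], put $g=2\omega(\cdot,J\cdot)$. Then $\partial_tg=-2\mathrm{Ric}$, $\Delta=\mathrm{tr}_\omega i\partial\bar\partial$ on functions, and $R=\mathrm{tr}_\omega\mathrm{Ric}(\omega)$. Write $\square=\partial_t-\Delta$ and $d^c=i(\bar\partial-\partial)$, so that $dd^c=2i\partial\bar\partial$ and $|d^cv|=|dv|$. Since $\square R=2|\mathrm{Ric}|^2$, we have $R\ge-C$.

Constants may change from line to line. They never depend on base points or scales.

### The Ricci potential

By [JS1, Proposition 2.1 and Lemma 4.1], which use the base-point-free theorem of Hacon–Xie [HX], there are a closed $(1,1)$-form $\theta$ and a smooth function $U$ on $X\times[0,1)$ with
$$i\partial\bar\partial U=\omega-\theta-(1-t)\mathrm{Ric}(\omega),\qquad 0\le\theta\le C\omega,\qquad|\square U|+|dU|\le C.\tag{2}$$
In the setting of Corollary 2 one takes $\theta=0$, and [HX] is not needed.

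### Heat kernel measures

Fix a base point $(x_0,t_0)$ with $\frac12\le t_0<1$. "At scale $\tau$" means at time $t_0-\tau$. Let
$$d\nu_\tau=(4\pi\tau)^{-n}e^{-f}dV$$
be the conjugate heat kernel measure based at $(x_0,t_0)$. It is a probability measure, and
$$\frac d{dt}\int F\,d\nu=\int\square F\,d\nu\tag{3}$$
for every smooth $F$. We write $\|\cdot\|_{p,\tau}$ for the $L^p(\nu_\tau)$ norm, and $\|\cdot\|_\tau$ and $(\cdot,\cdot)_\tau$ for the $L^2$ norm and inner product.

The defect of the shrinker equation is
$$S=\mathrm{Ric}+\nabla^2f-\frac g{2\tau},\qquad\varepsilon(\tau)=\tau\|S\|_\tau.$$
Perelman's pointed entropy satisfies $\mathcal W(0+)=0$, $\mathcal W'=-2\tau\|S\|_\tau^2$ and $\mathcal W\ge\mu(g(0),t_0)\ge-C$ [P]. Hence
$$\int_0^{t_0}\varepsilon(\tau)^2\,\frac{d\tau}\tau\le C.\tag{4}$$
By [B2, Proposition 5.13],
$$\int(|\nabla f|^2+R)\,d\nu_\tau\le\frac n\tau,\qquad\text{and so}\qquad\|\nabla f\|_\tau\le C\tau^{-1/2}.\tag{5}$$

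For $a>b\ge0$, let $P_{a,b}$ be the heat propagator from scale $a$ to scale $b$. The maximum principle gives
$$|\nabla P_{a,b}F|\le(a-b)^{-1/2}\sup|F|.\tag{6}$$
For $b>0$ and $1<p\le q<\infty$, Bamler's hypercontractivity theorem [B2, Theorem 12.1] states that
$$\|P_{a,b}F\|_{q,b}\le\|F\|_{p,a}\qquad\text{if}\quad\frac ab\ge\frac{q-1}{p-1}.\tag{7}$$

### One-forms

On one-forms, let $\Delta$ be the rough Laplacian, $\Delta_f=\Delta-\nabla_{\nabla f}$, and $D_t\beta=\partial_t\beta+\mathrm{Ric}(\beta)$. The derivative $D_t$ is compatible with the evolving metric. The Hodge heat equation reads $D_t\beta=\Delta\beta$, and we denote its propagator by $H_{a,b}$.

Bochner's formula, and the fact that $J$ commutes with $D_t$ and $\Delta$, give
$$H_{a,b}\,dh=dP_{a,b}h,\qquad H_{a,b}\,d^ch=d^cP_{a,b}h.$$
Solutions satisfy $\square|\beta|^2=-2|\nabla\beta|^2$. By Kato's inequality, $|H_{a,b}\beta|\le P_{a,b}|\beta|$. Thus (7) also holds for $H_{a,b}$.

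Let $\delta$ be the adjoint of $d$ in $L^2(\nu_\tau)$. The weighted Weitzenböck formula on one-forms is
$$d\delta+\delta d=-\Delta_f+\frac1{2\tau}+S.\tag{8}$$
Our convention for two-forms is $|d\beta|^2=\sum_{i<j}(\nabla_i\beta_j-\nabla_j\beta_i)^2$, so $|d\beta|^2\le2|\nabla\beta|^2$. Finally, define
$$[\beta]_\tau=\min_{h}\|\beta-dh\|_\tau=\max\{(\beta,\gamma)_\tau:\ \delta\gamma=0,\ \|\gamma\|_\tau\le1\}.$$
For smooth $\beta$, both extrema are attained at smooth objects, obtained by solving $\delta dh=\delta\beta$.

## 3. Linear estimates

**Proposition 3 (sharp decay modulo exact forms).** *For $0<b\le a\le t_0$ and every smooth one-form $\beta$,*
$$\frac{[H_{a,b}\beta]_b}{\sqrt b}\le\sqrt3\,\exp\Big(3\int_b^a\varepsilon\,\frac{d\tau}\tau\Big)\frac{[\beta]_a}{\sqrt a}\le\sqrt3\,e^{C\sqrt{\log(a/b)}}\,\frac{[\beta]_a}{\sqrt a}.$$

*Proof.* Take a smooth one-form $\gamma(b)$ with $\delta\gamma(b)=0$ and $\|\gamma(b)\|_b\le1$. Extend it to $\tau\in[b,a]$ by solving
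$$(D_t-\Delta)\gamma=-2\Delta_f\gamma.$$
This equation is $-D_t\gamma=\Delta\gamma-2\nabla_{\nabla f}\gamma$, which is forward parabolic in $\tau$ with smooth coefficients.

If $D_t\zeta=\Delta\zeta$, then (3) and integration by parts give
$$\frac d{dt}\int\langle\zeta,\gamma\rangle\,d\nu=\int\big(-2\langle\zeta,\Delta_f\gamma\rangle-2\langle\nabla\zeta,\nabla\gamma\rangle\big)\,d\nu=0.$$
So $\gamma(\tau)=H_{\tau,\tau'}^*\gamma(\tau')$ for $b\le\tau'\le\tau$. This has two consequences.

First, $H$ maps exact forms to exact forms, so $\delta\gamma(\tau)=0$ for every $\tau$.

Second, by (7), $H_{\tau,\tau/3}$ is a contraction from $L^{4/3}(\nu_\tau)$ to $L^2(\nu_{\tau/3})$. Put $E(\tau)=\|\gamma\|_\tau^2$. By duality,
$$\|\gamma\|_{4,\tau}^2\le E(\tau/3)\qquad(\tau\ge3b).\tag{9}$$

Using (3) again,
$$E'(\tau)=-\int\big(-4\langle\gamma,\Delta_f\gamma\rangle-2|\nabla\gamma|^2\big)\,d\nu_\tau=-2\|\nabla\gamma\|_\tau^2.$$
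Since $\delta\gamma=0$, formula (8) gives
$$2\|\nabla\gamma\|_\tau^2\ge\|d\gamma\|_\tau^2=\|\nabla\gamma\|_\tau^2+\frac E{2\tau}+\int S(\gamma,\gamma)\,d\nu_\tau.$$
By Cauchy–Schwarz and (9), for $\tau\ge3b$,
$$\|\nabla\gamma\|_\tau^2\ge\frac{E(\tau)}{2\tau}-\frac{\varepsilon(\tau)}\tau E(\tau/3).$$
Therefore $F(\tau)=\tau E(\tau)$ satisfies
$$F'(\tau)\le\frac{6\,\varepsilon(\tau)}\tau F(\tau/3)\qquad(\tau\ge3b).$$
For $\tau\le3b$ we have $F\le3b$, because $E\le1$. Gronwall's inequality, applied to $\max_{[b,\tau]}F$, now yields
$$aE(a)\le3b\exp\Big(6\int_b^a\varepsilon\,\frac{d\tau}\tau\Big).$$

Since $\delta\gamma(a)=0$,
$$(H_{a,b}\beta,\gamma(b))_b=(\beta,\gamma(a))_a\le[\beta]_a\,E(a)^{1/2}.$$
Maximizing over $\gamma(b)$ proves the first inequality. The second follows from (4) and Cauchy–Schwarz. ∎

The power $\sqrt{b/a}$ is optimal, as it is attained by rotation fields on $\mathbb C^n$.

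We next allow a source term. Let $v$ be a smooth function with $|\square v|\le K$ at scales $\tau\le a$, and put
$$Q_v(\tau)=\tau^{-1/2}[d^cv]_\tau .$$
Let $h$ attain the minimum in $[d^cv]_a$. Let $w$ solve $\square w=\square v$ with $w=0$ at scale $a$. Then $v-w$ solves the heat equation, so for $\tau\le a$,
$$d^cv=dP_{a,\tau}h+\beta_0+d^cw,\qquad\text{where }\ \beta_0=H_{a,\tau}\big(d^cv|_{a}-dh\big).\tag{10}$$
Duhamel's formula with (6), and then (7), give
$$|dw|\le2K\sqrt a,\qquad\|\beta_0\|_\tau\le\sqrt a\,Q_v(a),\qquad\|\beta_0\|_{4,\tau}\le\sqrt a\,Q_v(a)\ \ \text{if }\tau\le \tfrac a3.\tag{11}$$
In particular,
$$Q_v(\tau)\le\sqrt{a/\tau}\,\big(Q_v(a)+2K\big).\tag{12}$$

**Proposition 4.** *Let $0<a\le s\le t_0$, and suppose $|\square v|\le K$ at scales $\tau\le s$. Then*
$$\frac1a\int_0^a\|dd^cv\|_\tau^2\,d\tau\le Ce^{C\sqrt{\log(s/a)}}\big(Q_v(s)^2+K^2\big).$$

*Proof.* Choose scales $s=\tau_0\ge\dots\ge\tau_N=a$ with $\tau_{j-1}\le2\tau_j$ and $N\le1+\log_2(s/a)$. Put
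$$e_j=d^cv|_{\tau_j}-H_{\tau_{j-1},\tau_j}\big(d^cv|_{\tau_{j-1}}\big).$$
The first bound in (11), with starting scale $\tau_{j-1}$, gives $|e_j|\le CK\sqrt{\tau_j}$. Telescoping,
$$d^cv|_a=H_{s,a}\big(d^cv|_s\big)+\sum_{j=1}^NH_{\tau_j,a}e_j .$$
Apply Proposition 3 to each term, and absorb the factor $N$ into the exponential. This gives
$$Q_v(a)\le Ce^{C\sqrt{\log(s/a)}}\big(Q_v(s)+K\big).\tag{13}$$

By (10), $dd^cv=d\beta_0+dd^cw$ for $\tau\le a$. Integrating $\square|\beta_0|^2=-2|\nabla\beta_0|^2$ by means of (3) gives
$$\int_0^a\|d\beta_0\|_\tau^2\,d\tau\le2\int_0^a\|\nabla\beta_0\|_\tau^2\,d\tau\le aQ_v(a)^2.$$

For $w$ we have $\square|\nabla w|^2=-2|\nabla^2w|^2+2\langle\nabla w,\nabla\square v\rangle$, and $\nabla w=0$ at scale $a$. Using (3), integration by parts, (5) and (11), we obtain
$$\int_0^a\|\nabla^2w\|_\tau^2\,d\tau\le-\int_0^a\!\!\int(\square v)\,\Delta_fw\,d\nu_\tau\,d\tau\le CK\int_0^a\Big(\|\nabla^2w\|_\tau+K\sqrt{a/\tau}\Big)d\tau.$$
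By Young's inequality, the left side is at most $CK^2a$. Since $|dd^cw|^2\le2|\nabla^2w|^2$, the proposition follows from (13). ∎

To control $Q_U$ at the Type I scale, we use a Poincaré inequality with an error term.

**Lemma 5.** *For every smooth one-form $\beta$ and every $0<\tau\le t_0$,*
$$[\beta]_\tau^2\le2\sqrt{2\tau}\,\|\beta\|_\tau\|d\beta\|_\tau+8\,\varepsilon(\tau)\|\beta\|_{4,\tau}^2.$$

*Proof.* Rescale so that $2\tau=1$, and drop the subscript $\tau$. Then $\|S\|=2\varepsilon$. For $L>0$ put $\beta_L=(1+|\beta|^2/L^2)^{-1/2}\beta$. This form satisfies
$$|\beta_L|\le\min(L,|\beta|),\qquad|\beta-\beta_L|\le|\beta|^2/L.$$

Solve $\xi-\Delta_f\xi=\beta_L$. The maximum principle gives $|\xi|\le L$. Pairing the equation with $\xi$ gives $\|\nabla\xi\|\le\frac12\|\beta\|$, and hence $\|d\xi\|\le\|\beta\|$. By (8),
$$\zeta:=\beta-d\delta\xi=\delta d\xi+e,\qquad\text{where }\ e=\beta-\beta_L-S\xi.$$
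Since $d\zeta=d\beta$, we have $\|\zeta\|^2=(d\beta,d\xi)+(\zeta,e)$. It follows that
$$[\beta]^2\le\|\zeta\|^2\le2\|d\beta\|\,\|\beta\|+\|e\|^2\le2\|d\beta\|\,\|\beta\|+\big(L^{-1}\|\beta\|_4^2+2\varepsilon L\big)^2.$$
Taking the infimum over $L$ finishes the proof. ∎

## 4. A Morrey estimate for the Ricci tensor

From now on $\sigma=1-t_0$, so that $\sigma\le t_0$. The next lemma is a variant of the estimate behind [JS1]. We give a direct proof that avoids compactness theory.

**Lemma 6.** $Q_U(\sigma)\le C$.

*Proof.* Put
$$a_k=6^{-k}t_0,\qquad q_k=1+Q_U(a_k),\qquad\eta_k^2=\int_{a_{k+1}}^{a_k}\varepsilon^2\,\frac{d\tau}\tau.$$
By (2) we have $q_0\le C$, and by (4) we have $\sum_k\eta_k^2\le C$.

Suppose $a_{k+1}\ge\sigma$, and let $I=[a_k/6,a_k/3]$. By (3), (5) and $R\ge-C$,
$$2\int_I\|\mathrm{Ric}\|_\tau^2\,d\tau=\int R\,d\nu_{a_k/6}-\int R\,d\nu_{a_k/3}\le\frac C{a_k}.$$
For $\tau\in I$ we have $1-t=\sigma+\tau\le a_k$. So (2) gives $|dd^cU|\le C+Ca_k|\mathrm{Ric}|$, and the average of $\|dd^cU\|_\tau^2$ over $I$ is at most $C$. By Chebyshev's inequality, there is $\tau\in I$ with
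$$\|dd^cU\|_\tau\le C\qquad\text{and}\qquad\varepsilon(\tau)\le C\eta_k.$$

Use (10) with $v=U$ and $a=a_k$, and put $\beta=\beta_0+d^cw$ at this scale $\tau$. The form $\beta$ differs from $d^cU$ by an exact form, and (11) gives $\|\beta\|_{4,\tau}\le C\sqrt\tau\,q_k$. Lemma 5 therefore yields
$$Q_U(\tau)^2\le Cq_k+C\eta_kq_k^2.$$
By (12), $q_{k+1}\le C(1+Q_U(\tau))$. Young's inequality then gives
$$q_{k+1}^2\le\tfrac12(1+C\eta_k^2)\,q_k^2+C.$$

Since $\prod_k(1+C\eta_k^2)\le C$, iteration shows that $q_k\le C$ whenever $a_k\ge\sigma$. The last such $k$ has $a_k<6\sigma$, so one more application of (12) completes the proof. ∎

**Proposition 7.** *For every base point with $t_0\ge\frac12$ and every $0<a\le\sigma$,*
$$\frac1a\int_0^a\!\!\int_X|\mathrm{Ric}|^2\,d\nu_\tau\,d\tau\le\frac C{\sigma^2}\,e^{C\sqrt{\log(\sigma/a)}}.\tag{14}$$

*Proof.* By (2), $\sigma|\mathrm{Ric}|\le C(1+|dd^cU|)$ at all times $t\le t_0$. Apply Proposition 4 with $v=U$ and $s=\sigma$, and use Lemma 6. ∎

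The case $a=\sigma$, together with (3) and (5), recovers the theorem of Jian–Song:
$$-C\le R(x_0,t_0)=\int R\,d\nu_\sigma+2\int_0^\sigma\|\mathrm{Ric}\|_\tau^2\,d\tau\le\frac C\sigma.\tag{15}$$
Theorem 1 comes from the range $a\ll\sigma$.

## 5. Proof of Theorem 1

The flow is smooth on $X\times[0,\frac9{10}]$, so in (a), (b) and (d) we may assume $t_0\ge\frac9{10}$.

### Part (c)

Let $r=r(x_0,t_0)$. On $B_{t_0}(x_0,r)$, the metrics $g(t)$ with $t\in[t_0-r^2,t_0]$ are uniformly equivalent. By Perelman's noncollapsing theorem [P] and the curvature bound, their injectivity radii at $x_0$ are at least a fixed multiple of $r$.

Fix a smooth $\phi:[0,\infty)\to[0,1]$ with $\phi=1$ on $[0,\frac12]$ and $\phi=0$ on $[1,\infty)$. For a small fixed $c>0$, the function
$$\chi(y,t)=\phi\Big(\frac{d_t(x_0,y)}{cr}\Big)\,\phi\Big(\frac{t_0-t}{r^2}\Big)$$
is smooth and is supported where $|\mathrm{Rm}|\le r^{-2}$. Hessian comparison and the bound $|\partial_td_t|\le C/r$ on its support give $|\nabla\chi|^2+|\square\chi|\le Cr^{-2}$.

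We have $\square|\mathrm{Ric}|^2\le-2|\nabla\mathrm{Ric}|^2+C|\mathrm{Rm}||\mathrm{Ric}|^2$. Absorbing the cross term by Young's inequality, we get
$$\square\big(\chi^2|\mathrm{Ric}|^2\big)\le Cr^{-2}|\mathrm{Ric}|^2.$$
Integrate this using (3), and apply (14) with $a=r^2$:
$$|\mathrm{Ric}|^2(x_0,t_0)\le\frac C{r^2}\int_0^{r^2}\|\mathrm{Ric}\|_\tau^2\,d\tau\le\frac C{\sigma^2}\,e^{C\sqrt{\log(\sigma/r^2)}}.\qquad∎$$

### Part (a)

We use the following known estimate, in which $\boldsymbol\nu[g,\tau]=\inf_{0<\tau'<\tau}\mu(g,\tau')$.

> Let $g(t)$, $t\in[-2,0]$, be a Ricci flow on a closed $2n$-manifold with $\boldsymbol\nu[g(-2),4]\ge-A$ and $|R|\le A$. Let $\varrho(y)$ be the largest $\varrho\le\frac12$ such that $|\mathrm{Rm}|\le\varrho^{-2}$ on $B_0(y,\varrho)\times[-\varrho^2,0]$. Then $\int_{B_0(x,1/2)}\varrho^{-2}\,dV_0\le C(n,A)$ for every $x$.

This is Bamler's integral bound for the curvature radius [B1, Theorem 1.7], combined with backward pseudolocality [BZ, Theorem 1.5] and the upper volume bound [B2, Theorem 8.1].

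Apply it to our flow on $[t_0-8\sigma,t_0]$, rescaled by $(4\sigma)^{-1}$. The hypotheses hold uniformly, by (15) and Perelman's monotonicity. We obtain
$$\int_{B_{t_0}(x,\sqrt\sigma)}\frac\sigma{r(y,t_0)^2}\,dV_{t_0}(y)\le C\sigma^n.$$
By part (c),
$$\log^2(2+\sigma|\mathrm{Ric}|)\le C_0\big(1+\log(\sigma/r^2)\big)$$
for some constant $C_0$. With $c=1/C_0$, the integrand in the first assertion of (a) is at most $e\sigma/r^2$. This proves that assertion.

Since $p\log y\le c\log^2y+p^2/(4c)$, it follows that
$$\int_{B_{t_0}(x,\sqrt\sigma)}(\sigma|\mathrm{Ric}|)^p\,dV_{t_0}\le Ce^{p^2/(4c)}\sigma^n.$$
By (15) and Perelman's noncollapsing theorem, balls of radius $\sqrt\sigma/2$ have volume at least $C^{-1}\sigma^n$. A maximal $\sqrt\sigma$-separated set therefore has at most $C\sigma^{-n}\mathrm{Vol}(X,g(t_0))$ points. The balls of radius $\sqrt\sigma$ about these points cover $X$. Summing over them and taking $p$-th roots gives the second assertion. ∎

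### Part (b)

Let $\tau_k=2^{-k}\sigma$ for $k\ge1$. Write $\nu_{y,t';t}$ for the conjugate heat kernel measure at time $t$ based at $(y,t')$, and put
$$u_k(y)=2\int_{t_0-2\tau_k}^{t_0-\tau_k}\int_X|\mathrm{Ric}|^2\,d\nu_{y,\,t_0-\tau_k;\,t}\,dt.$$
Duhamel's formula for $\square R=2|\mathrm{Ric}|^2$ gives
$$R(\cdot,t_0)=P_{\sigma,0}\big(R(\cdot,t_0-\sigma)\big)+\sum_{k\ge1}P_{\tau_k,0}\,u_k.$$

Apply (14) at the base point $(y,t_0-\tau_k)$ with $a=\tau_k$. The remaining time at this base point is $\sigma+\tau_k\in[\sigma,2\sigma]$, so
$$0\le u_k\le C\sigma^{-2}\tau_k\,e^{C\sqrt k}.$$
In particular the series converges uniformly. Summing the Lipschitz bounds given by (6) and (15), we obtain
$$|\nabla R|(\cdot,t_0)\le C\sigma^{-3/2}\Big(1+\sum_{k\ge1}2^{-k/2}e^{C\sqrt k}\Big)\le C\sigma^{-3/2}.\qquad∎$$

### Part (d)

We first record a crude polynomial bound. By [JS2, Proposition 3.1], $\omega(t)\le C(1-t)^{-N}\omega_0$ for some $N$. By (15) and $\partial_t\log(\omega^n/\omega_0^n)=-R$, we also have $\omega(t)^n\ge(1-t)^C\omega_0^n$. After increasing $N$, it follows that
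$$L^{-1}\omega_0\le\omega\le L\omega_0\quad\text{on }X\times[0,t],\qquad L=C(1-t)^{-N}.$$
Under such a two-sided bound, Sherman–Weinkove [SW, Theorem 1.1] bound $|\mathrm{Rm}|$, away from time $0$, by a constant times a fixed power of $L$. Together with Shi's estimates, this gives
$$|\nabla^j\mathrm{Rm}|\le C_j(1-t)^{-N_j}\qquad(j\ge0).\tag{16}$$
Hence $\log(\sigma/r^2)\le C\log(1/\sigma)$, and part (c) proves the case $k=1$.

We proceed by induction on $k$, with constants now depending on $k$. Write $O^*(\sigma^{-m})$ for a quantity bounded by $C\sigma^{-m}e^{C\sqrt{\log(1/\sigma)}}$. Assume (d) holds for the orders $1,\dots,k$, and put
$$v=\partial_t^k\log(\omega^n/\omega_0^n).$$
The flow equation gives $\partial_t^{k+1}\omega=i\partial\bar\partial v$.

Let $A_j=\omega^{-1}\partial_t^j\omega$. Then $v$ is a universal linear combination of traces $\mathrm{tr}(A_{j_1}\cdots A_{j_l})$ with $\sum j_i=k$. Likewise $\partial_tv$ is such a combination with $\sum j_i=k+1$. Its only term containing $A_{k+1}$ is $\mathrm{tr}A_{k+1}=\Delta v$. The induction hypothesis therefore gives
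$$v=O^*(\sigma^{-k}),\qquad\square v=O^*(\sigma^{-k-1})\qquad\text{on }X\times[t_0-2\sigma,t_0].$$

By (6) and Duhamel's formula, $|dv|=O^*(\sigma^{-k-1/2})$ at scale $\sigma$. Thus $Q_v(\sigma)=O^*(\sigma^{-k-1})$. For any fixed $M\ge1$, Proposition 4 with $s=\sigma$ and $a=\sigma^M$ yields
$$\frac1a\int_0^a\|dd^cv\|_\tau^2\,d\tau=O^*(\sigma^{-2k-2}).$$

By (3), the left side differs from $|dd^cv|^2(x_0,t_0)$ by at most
$$a\sup_{X\times[t_0-a,t_0]}\big|\square|dd^cv|^2\big|.$$
The function $\square|dd^cv|^2=4\,\square|\partial_t^{k+1}\omega|^2$ is a universal polynomial in the curvature and its covariant derivatives. By (16), we can choose $M$, independently of $(x_0,t_0)$, so that this difference is at most $C$. Hence $|\partial_t^{k+1}\omega|(x_0,t_0)=O^*(\sigma^{-k-1})$. This completes the induction and the proof of Theorem 1. ∎
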